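\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Kol}{\operatorname{Kol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Random polytopes]{Sharp normal approximation for random polytopes in an arbitrary convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the volume and the face numbers of a random polytope in a convex body $K\subset\R^d$ are asymptotically normal, in every dimension and with no assumption on $K$. Their variances have the order of the volume $W$ of the wet part, as conjectured by B\'ar\'any and Reitzner. The Kolmogorov distance to the normal law is $O(W^{-1/2})$ for $d\le3$, $O(W^{-1/2}\log W)$ for $d=4$ and $O(W^{-1/(d-2)})$ for $d\ge5$, with constants depending only on $d$. Each of these rates is best possible. For $d\ge4$ the worst case is a circular cone.
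\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$, let $K\subset\R^d$ be a convex body, and let $\eta$ be a Poisson process of unit intensity in $K$. The convex hull $\Pi_K$ of $\eta$ is the \emph{Poisson polytope}. We write $A=|K\setminus\Pi_K|$ for the missed volume, $f_j$ for the number of $j$-dimensional faces of $\Pi_K$, and $N=f_0$ for the number of vertices. The letter $X$ stands for any one of $A,f_0,\dots,f_{d-1}$, and
\[
\Kol(X)=\sup_{x\in\R}\Bigl|P\Bigl(\frac{X-\E X}{\sqrt{\Var X}}\le x\Bigr)-\Phi(x)\Bigr|,
\]
where $\Phi$ is the standard normal distribution function. Let $W$ be the volume of the \emph{wet part}, the union of all caps of $K$ of volume at most $1$. All implied constants depend only on $d$. Our main result is the following.

\begin{theorem}\label{clt}
For every convex body $K\subset\R^d$ of sufficiently large volume, and for each $X\in\{A,f_0,\dots,f_{d-1}\}$,
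\begin{equation}
\Kol(X)\ll\varepsilon_d(W):=
\begin{cases}
W^{-1/2},& d=2,3,\\
W^{-1/2}\log W,& d=4,\\
W^{-1/(d-2)},& d\ge5.
\end{cases}
\end{equation}
\end{theorem}

In the plane, after the work of Groeneboom \cite{Gro} and Hsing \cite{Hsi} on polygons and discs, Pardon \cite{Par1} proved a central limit theorem for all $K$, with error $W^{-1/2}\log^2W$. The logarithm was removed for the vertex number in a polygon by Gusakova, Reitzner and Th\"ale \cite{GRT}, and very recently for all planar $K$ by Th\"ale \cite{Tha}. Thus the case $d=2$ of Theorem \ref{clt} is Th\"ale's theorem. For $d\ge3$, central limit theorems were known for smooth bodies of positive curvature \cite{Rei,Vu,LSY} and for polytopes \cite{BR2}. The case of a general body was raised in \cite{Par1} and is recorded as open, even without a rate, in \cite{Tha}. The proofs in \cite{Par1,Tha} depend on the cyclic order of directions in the plane. We use instead an inequality for overlapping caps, Theorem \ref{overlap}, which holds in all dimensions.

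The same inequality determines the order of the variance.

\begin{theorem}\label{var}
Under the assumptions of Theorem \ref{clt}, we have $\Var X\asymp W$.
\end{theorem}

The lower bound is due to B\'ar\'any and Reitzner \cite{BR1}, who conjectured the upper bound. That bound was known for smooth bodies \cite{Rei}, for polytopes \cite{BR1} and in the plane \cite{Par1,BS}. The expectation $\E X$ is also known to have order $W$ \cite{BL,Bar1}. The possible growth of $W$ is described by
\begin{equation}\label{growth}
\log^{d-1}|K|\ll W\ll|K|^{(d-1)/(d+1)};
\end{equation}
see \cite{BL,Bar2}. In particular $\varepsilon_d(W)\to0$ uniformly in $K$ as $|K|\to\infty$.

In view of Theorem \ref{var}, one might expect the rate $W^{-1/2}$ in every dimension. This is the rate for smooth bodies \cite{LSY}, and for a fixed polytope the rate $W^{-1/2+o(1)}$ is known \cite{BR2}. For general bodies it fails as soon as $d\ge4$, and Theorem \ref{clt} cannot be improved in any dimension.

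\begin{theorem}\label{sharp}
\textup{(i)} If $d\le3$, then $\Kol(f_j)\asymp\varepsilon_d(W)$ for every $j$ and every $K$ of sufficiently large volume.

\textup{(ii)} If $d\ge4$ and $K$ is a circular cone of sufficiently large volume, then $\Kol(A)\asymp\Kol(N)\asymp\varepsilon_d(W)$.
\end{theorem}

Part (i) is the usual obstruction for integer-valued variables. Part (ii) comes from rare points close to the apex, each of which swallows many vertices. We make no claim about lower bounds for the remaining functionals beyond $\Kol(f_j)\gg W^{-1/2}$.

\subsection{The uniform model}
Let $P_{K,n}$ be the convex hull of $n$ independent uniform points of $K$. After a dilation we may suppose that $|K|=n$, and we define $W$ with this normalization.

\begin{corollary}\label{uniform}
For $|K|=n$ sufficiently large, Theorems \ref{clt}, \ref{var} and \ref{sharp} hold with $P_{K,n}$ in place of $\Pi_K$.
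\end{corollary}

In particular, the volume and the face numbers of $P_{K,n}$ satisfy a central limit theorem as $n\to\infty$, uniformly over all convex bodies in $\R^d$. The planar case is due to Pardon \cite{Par2}, and with the optimal rate to Th\"ale \cite{Tha}.

\section{The basic decomposition}

We do not split $X$ itself into local pieces. We split the effect of inserting one or two points. Cover the caps of $K$ economically by caps $C_i$ of volumes about $1,2,4,\dots$, and put
\[
m(x)=\sum_i\omega_i\1_{C_i}(x),\qquad G(x,y)=\sum_i\omega_i\1_{C_i}(x)\1_{C_i}(y),
\]
where $\omega_i$ is exponentially small in the volume of $C_i$. Inserting $x$ changes $X$ by about $m(x)$ at most, and the interaction of two inserted points is about $G(x,y)$ at most. Planar analogues of $m$ and $G$ are used in \cite{Tha}, where the integrals $\int G(x,y)\,dy$ are controlled through the exponential decay of the overlap of two caps. In higher dimensions we prove two other estimates:
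\begin{equation}\label{two}
G\text{ is a bounded operator on }L^2(K),\qquad |\{m>T\}|\ll WT^{-p},
\end{equation}
where, throughout the paper,
\begin{equation}\label{defp}
p=2+\frac{2}{\max(d-2,1)}.
\end{equation}
The first estimate gives Theorem \ref{var}. The second gives a third moment exactly when $p>3$, which explains the change of behaviour at $d=4$. The argument is arranged as follows.
\begin{itemize}
\item In Section \ref{secsec} we prove an $L^2$ inequality for the sections of a convex function. Partial Legendre transforms factor it into one-dimensional inequalities.
\item In Section \ref{countsec} we count the sections through a given point, and in Section \ref{overlapsec} we pass from sections to caps.
\item In Section \ref{momentsec} we bound the differences of $X$ and prove \eqref{two}.
\item In Section \ref{depsec} we show that the kernel appearing in Stein's method is concentrated.
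\end{itemize}
The three theorems are deduced in Sections \ref{varsec}--\ref{sharpsec}, and Corollary \ref{uniform} in the Appendix.

\section{Notation and definitions}

We write $|S|$ for Lebesgue measure in the appropriate dimension and $S^\circ$ for the polar of $S$. The letters $c,C$ denote positive constants depending only on the dimension, and $|K|$ is assumed large in terms of $d$. For $q>1$, the quantity $\|u\|_{q,\infty}=\sup_{T>0}T|\{|u|>T\}|^{1/q}$ is equivalent to a norm. We use two standard facts about a convex body $S\subset\R^k$. First, $|S|\,|(S-S)^\circ|\asymp1$, by John's theorem. Second, if $S$ has a chord of length $w$ and $S'$ is the orthogonal projection of $S$ along that chord, then $|S|\ge w|S'|/k$.

\begin{definition}
A \emph{cap} of $K$ is an intersection of $K$ with a closed half-space that has positive volume; it may equal $K$. We let $K(t)$ be the union of all caps of volume at most $t$, so that $W=|K(1)|$. A convex set is \emph{empty} if its interior contains no sample point.
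\end{definition}

The estimate behind \eqref{growth} is
\begin{equation}\label{wet}
t\log^{d-1}(|K|/t)\ll|K(t)|\ll t\,(|K|/t)^{(d-1)/(d+1)}\qquad(0<t\le c|K|).
\end{equation}
We need the economic cap covering theorem of B\'ar\'any and Larman \cite{BL,Bar1} in the following form; see \cite[Theorem 2.5]{BR2}.

\begin{lemma}\label{cover}
Let $0<t\le(2d)^{-2d}|K|$. There are finitely many caps $C_i$ and pairwise disjoint convex sets $C_i'\subset C_i$ with $|C_i'|\asymp|C_i|\asymp t$, such that every cap of volume at most $t$ lies in some $C_i$.
\end{lemma}

For a functional $F$ of $\eta$, put $D_xF=F(\eta\cup\{x\})-F(\eta)$ and $D^2_{x,y}F=D_yD_xF$. For $0\le s\le1$, let $\eta^s$ be obtained from $\eta$ by keeping each point with probability $s$ and adding an independent Poisson process of intensity $1-s$. Put $P_sF=\E[F(\eta^s)\mid\eta]$. This operator preserves positivity and contracts every $L^q$. We use the following facts from \cite[Chapters 18 and 20]{LP} and \cite{LPS}:
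\begin{gather}
\Var F\le\E\int_K(D_xF)^2\,dx,\label{poincare}\\
\Cov(F,F')=\E\int_KD_xF'\int_0^1P_sD_xF\,ds\,dx,\qquad D_yP_sF=sP_sD_yF.\label{mehler}
\end{gather}
All our functionals and their differences grow at most polynomially in the number of points, so the integrability conditions for these formulas hold. Since $\eta$ and $\eta^s$ are independent and identically distributed given their common part, we also have
\begin{equation}\label{psd}
\E[F\,P_sF]\ge(\E F)^2.
\end{equation}

\section{Sections of a convex function}\label{secsec}

In this section and the next, $k\ge1$, and $\phi:\R^k\to\R\cup\{+\infty\}$ is a lower semicontinuous convex function that is finite exactly on a convex body $\Omega$. Constants depend only on $k$.

\begin{definition}
Let $\phi^*$ be the Legendre transform of $\phi$. The \emph{gap} of $\phi$ is
\[
\Delta(x,\xi)=\phi(x)+\phi^*(\xi)-\langle x,\xi\rangle\ge0 .
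\]
The \emph{section} of slope $\xi$ is $S(\xi)=\{x:\Delta(x,\xi)\le1\}$. For $x\in\inte\Omega$, the \emph{dual section} is $S^*(x)=\{\xi:\Delta(x,\xi)\le1\}$.
\end{definition}

Both sets are convex bodies. The convex function $\Delta(\cdot,\xi)$ attains the value $0$. Hence for $\lambda\ge1$ the set $\{\Delta(\cdot,\xi)\le\lambda\}$ lies in the image of $S(\xi)$ under the dilation of ratio $\lambda$ about a zero. The same is true of $\Delta(x,\cdot)$ for $x\in\inte\Omega$, because $\phi$ has a subgradient at $x$. For $x,y\in\Omega$ and all $\xi,\zeta$ we have the identity
\begin{equation}\label{four}
\Delta(x,\xi)+\Delta(y,\zeta)=\Delta(x,\zeta)+\Delta(y,\xi)+\langle y-x,\xi-\zeta\rangle .
\end{equation}

\begin{lemma}\label{stable}
Let $S=S(\xi)$. If $\zeta-\xi\in(S-S)^\circ$, then $\Delta(x,\zeta)\le\Delta(x,\xi)+1$ for all $x\in S$. If $\zeta-\xi\in\frac12(S-S)^\circ$, then moreover $|\{\Delta(\cdot,\zeta)\le2\}|\le4^k|S|$.
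\end{lemma}

\begin{proof}
Let $x_0$ be a zero of $\Delta(\cdot,\xi)$. Given $x\in S$ and $y\in\Omega$, put $\lambda=\max(1,\Delta(y,\xi))$ and write $y=x_0+\lambda(y'-x_0)$ with $y'\in S$. Then
\[
y-x=(y'-x)+(\lambda-1)(y'-x_0)\in\lambda(S-S).
\]
If $y$ is a zero of $\Delta(\cdot,\zeta)$, then \eqref{four} gives $\Delta(x,\zeta)\le\Delta(x,\xi)-\Delta(y,\xi)+\lambda$, which proves the first claim. For the second, take $x=x_0$ and any $y$ with $\Delta(y,\zeta)\le2$. Then \eqref{four} gives $\Delta(y,\xi)\le2+\lambda/2$, so $\Delta(y,\xi)\le4$.
\end{proof}

\begin{lemma}\label{oned}
Let $k=1$. For $x\in\inte\Omega$, put $\ell(\xi)=|S(\xi)|$, $\ell^*(x)=|S^*(x)|$ and $\rho=\ell(\xi)\ell^*(x)$.
\begin{enumerate}
\item[(a)] If $\Delta(x,\xi)\le1$, then $\rho\ge1$.
\item[(b)] For $L>0$, each of the sets $\{\xi\in S^*(x):\ell(\xi)\ge L\}$ and $\{x\in S(\xi):\ell^*(x)\ge L\}$ has measure at most $8/L$.
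\item[(c)] For $r\ge0$, the kernel $b_r=\1\{\Delta\le1,\ 2^r\le\rho<2^{r+1}\}$ defines an operator on $L^2(\R)$ of norm $\ll2^{-r/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{stable}, the interval $\{\Delta(x,\cdot)\le2\}$ has length at least $2/\ell(\xi)$. Its length is at most $2\ell^*(x)$.

(b) If $\xi$ is in the first set, then $S(\xi)$ contains $x$ and one of $x\pm L/2$. If the same sign works for $\xi$ and $\zeta$, then \eqref{four} gives $|\xi-\zeta|L/2\le2$. So the set is covered by two intervals of length $4/L$. The second set is treated in the same way.

(c) By (b), $\int b_r\,d\xi\le8\cdot2^{-r}\ell^*(x)$ and $\int b_r\,dx\le8\cdot2^{-r}\ell(\xi)$. On the support of $b_r$ we have $\ell^*(x)\le2^{r+1}/\ell(\xi)$. Therefore
\begin{align*}
\Bigl(\iint b_r|f(x)g(\xi)|\,dx\,d\xi\Bigr)^2&\le\iint\frac{b_rf(x)^2}{\ell^*(x)}\,dx\,d\xi\ \iint b_rg(\xi)^2\ell^*(x)\,dx\,d\xi\\
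&\le8\cdot2^{-r}\|f\|_2^2\cdot16\|g\|_2^2.\qedhere
\end{align*}
\end{proof}

We return to general $k$. Write $x_{\le j}=(x_1,\dots,x_j)$, and similarly $x_{<j}$, $x_{>j}$, $x_{\ge j}$. For $0\le j\le k$, put
\[
\psi_j(\xi_{\le j},x_{>j})=\min_{x_{\le j}}\Bigl(\phi(x)-\sum_{i\le j}x_i\xi_i\Bigr),
\]
so that $\psi_0=\phi$ and $\psi_k=-\phi^*$. Let $x\in\inte\Omega$. The function $s\mapsto\psi_{j-1}(\xi_{<j},s,x_{>j})$ is convex and lower semicontinuous, and it is finite exactly on a compact interval with $x_j$ in its interior. Its Legendre transform is $-\psi_j(\xi_{<j},\cdot,x_{>j})$. So its gap at $(x_j,\xi_j)$ is
\[
\Delta_j=\psi_{j-1}(\xi_{<j},x_{\ge j})-\psi_j(\xi_{\le j},x_{>j})-x_j\xi_j\ge0 .
\]
Let $\ell_j,\ell_j^*,\rho_j$ be the quantities of Lemma \ref{oned} for this function at $(x_j,\xi_j)$. Like $\Delta_j$, they depend only on $(\xi_{\le j},x_{\ge j})$. The gaps telescope:
\begin{equation}\label{telescope}
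\Delta=\Delta_1+\dots+\Delta_k .
\end{equation}
For a vector $r=(r_1,\dots,r_k)$ of nonnegative integers, put $\bar r=r_1+\dots+r_k$ and $r'=\bar r-r_k$, and define
\[
B_r(x,\xi)=\1\{x\in\inte\Omega,\ \Delta(x,\xi)\le1,\ 2^{r_j}\le\rho_j<2^{r_j+1}\text{ for all }j\}.
\]
By \eqref{telescope} and Lemma \ref{oned}(a), $\sum_rB_r=\1\{\Delta\le1\}$ on $\inte\Omega\times\R^k$.

\begin{proposition}\label{ltwo}
The kernel $B_r$ defines an operator on $L^2(\R^k)$ of norm $\ll2^{-\bar r/2}$. Consequently the kernel $\1\{\Delta\le1\}$ has norm $\ll1$, that is,
\begin{equation}\label{bessel}
\int_{\R^k}\Bigl(\int_{S(\xi)}f(x)\,dx\Bigr)^2d\xi\ll\|f\|_2^2 .
\end{equation}
\end{proposition}

\begin{proof}
We have $B_r\le\prod_jb^{(j)}$, where $b^{(j)}=\1\{\Delta_j\le1,\ 2^{r_j}\le\rho_j<2^{r_j+1}\}$, taken to be $0$ unless $x_{\ge j}$ is interior to the corresponding projection of $\Omega$. Integration against $b^{(j)}$ in the variable $x_j$ maps functions of $(\xi_{<j},x_j,x_{>j})$ to functions of $(\xi_{<j},\xi_j,x_{>j})$. By Lemma \ref{oned}(c), applied for each fixed $(\xi_{<j},x_{>j})$, this map has norm $\ll2^{-r_j/2}$ on $L^2(\R^k)$. Since $b^{(j)}$ does not involve $x_{<j}$ or $\xi_{>j}$, the composition of these maps for $j=1,\dots,k$ has kernel $\prod_jb^{(j)}$. This proves the first claim. The second follows by summing over $r$.
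\end{proof}

\section{A counting estimate}\label{countsec}

Fix $x\in\inte\Omega$ and $r$, and put
\[
\Xi=\{\xi:B_r(x,\xi)=1\},\qquad Q=\{\zeta:\Delta(x,\zeta)\le2\}.
\]
By Lemma \ref{stable}, the section $S(\xi)$ hardly changes as $\xi$ ranges over a set of volume about $1/|S(\xi)|$. So $\int_\Xi|S(\xi)|\,d\xi$ counts the essentially different sections with slope in $\Xi$. We bound it by combining a volume estimate in the $\xi$ variable with one in the $x$ variable. A similar balance between a body and its polar is used to count Macbeath regions in \cite{AAFM}.

Let $Q_j$ be the projection of $Q$ to the first $j$ coordinates, with $|Q_0|=1$. Let $w_j$ be the length of the longest chord of $Q_j$ parallel to the $j$th axis. Given $\zeta_{\le j}$, we can choose $\zeta_{j+1},\dots,\zeta_k$ in turn so that $\Delta_{j+1}=\dots=\Delta_k=0$. Hence
\begin{equation}\label{Qj}
Q_j=\{\zeta_{\le j}:\Delta_1+\dots+\Delta_j\le2\}.
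\end{equation}

\begin{lemma}\label{contain}
For $\xi\in\Xi$ we have $\ell_j^*\le w_j$ for all $j$, and $S(\xi)-x\subset C2^{\bar r}(Q-Q)^\circ$.
\end{lemma}

\begin{proof}
Let $I_j=\{s:(\xi_{<j},s)\in Q_j\}$. By \eqref{Qj}, this is a sublevel set of $\Delta_j$, as a function of $\xi_j$, at a level between $1$ and $2$. So $\ell_j^*\le|I_j|\le2\ell_j^*$, and in particular $\ell_j^*\le w_j$. By Lemma \ref{stable}, moving $\xi_j$ by $1/\ell_j$ raises $\Delta_j$ by at most $1$. Since $\Delta(x,\xi)\le1$, the points $\xi_j\pm1/\ell_j$ lie in $I_j$. Thus $\xi_j$ has distance at least $\theta_j|I_j|$ from both ends of $I_j$, where $\theta_j=1/(2\rho_j)$. It follows that
\begin{equation}\label{interval}
\xi_j\in\theta_js+(1-\theta_j)I_j\qquad\text{for every }s\in I_j .
\end{equation}

Let $\zeta\in Q$. Starting from $\zeta^0=\zeta$, we construct points $\zeta^j\in Q$ whose first $j$ coordinates are $\xi_{\le j}$. The $j$th coordinate of $\zeta^{j-1}$ lies in $I_j$. By \eqref{interval} we can therefore take $\zeta^j=\theta_j\zeta^{j-1}+(1-\theta_j)\omega^j$, for a suitable $\omega^j\in Q$ whose first $j-1$ coordinates are $\xi_{<j}$. After $k$ steps we obtain
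\[
\xi=\theta\zeta+(1-\theta)\omega,\qquad\omega\in Q,\qquad\theta=\prod_j\theta_j\gg2^{-\bar r}.
\]
Now let $y\in S(\xi)$. By \eqref{four}, $\langle y-x,\zeta'-\xi\rangle\le3$ for all $\zeta'\in Q$. Taking $\zeta'=\zeta$ and $\zeta'=\omega$ gives
\[
-3(1-\theta)/\theta\le\langle y-x,\zeta-\xi\rangle\le3 .
\]
As $\zeta\in Q$ was arbitrary, $y-x\in(3/\theta)(Q-Q)^\circ$.
\end{proof}

\begin{proposition}\label{count}
We have
\[
\int_\Xi|S(\xi)|\,d\xi\ll(1+r')\,2^{((k-1)r_k+(k-2)r')/2}.
\]
\end{proposition}

\begin{proof}
Let $\xi\in\Xi$. Minimizing $\Delta(y,\xi)$ over $y_{<k}$ gives $\Delta_k$ evaluated at $y_k$. So the projection of $S(\xi)$ to the last axis is an interval of length $\ell_k$ containing $x_k$. Since $\pm w_ke_k\in Q-Q$, Lemma \ref{contain} gives
\[
2^{r_k}/w_k\le\ell_k\ll2^{\bar r}/w_k .
\]
Hence $\Xi$ is a union of $O(1+r')$ sets $\Xi_L=\{\xi\in\Xi:L\le\ell_k<2L\}$.

On $\Xi_L$ we have $\Delta_j\le1$ for all $j$, together with $\ell_k\ge L$ and $\ell_j\ge2^{r_j}/w_j$ for $j<k$. Integrate in the order $\xi_k,\xi_{k-1},\dots,\xi_1$, using Lemma \ref{oned}(b) each time. Since $|Q_j|\ge w_j|Q_{j-1}|/j$, we get
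\begin{equation}\label{dualvol}
|\Xi_L|\ll\frac1L\prod_{j<k}w_j2^{-r_j}\ll\frac{2^{-r'}|Q_{k-1}|}{L}.
\end{equation}

Every section with slope in $\Xi_L$ lies in
\[
U=x+\{y\in C2^{\bar r}(Q-Q)^\circ:|y_k|\le2L\}.
\]
The largest slice of the symmetric body $(Q-Q)^\circ$ orthogonal to $e_k$ is the central one. That slice is $(Q_{k-1}-Q_{k-1})^\circ$, so
\begin{equation}\label{primalvol}
|U|\ll\frac{L\,2^{(k-1)\bar r}}{|Q_{k-1}|}.
\end{equation}
By \eqref{bessel} with $f=\1_U$, we have $\int_{\Xi_L}|S(\xi)|^2d\xi\ll|U|$. The Cauchy--Schwarz inequality, \eqref{dualvol} and \eqref{primalvol} now give
\[
\int_{\Xi_L}|S(\xi)|\,d\xi\ll(|\Xi_L|\,|U|)^{1/2}\ll2^{((k-1)\bar r-r')/2}.
\]
Summing over $L$ completes the proof.
\end{proof}

The exponent of $r'$ here is strictly smaller than that of $r_k$. This lets us interpolate between Propositions \ref{ltwo} and \ref{count} with no logarithmic loss, by a splitting argument in the manner of Bourgain \cite{Bou}.

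\begin{proposition}\label{weak}
Let $k=d-1$ and $\tau>0$. Let $E\subset\R^k$ be a measurable set on which $|S(\xi)|\ge\tau$, and put $u(x)=\tau|\{\xi\in E:x\in S(\xi)\}|$. Then $|\{u>T\}|\ll\tau^2|E|\,T^{-p}$ for all $T>0$.
\end{proposition}

\begin{proof}
Put $a=\max(k-1,1)/2$, so that $p=2+1/a$. Almost everywhere $u=\sum_ru_r$, where $u_r(x)=\tau\int_EB_r(x,\xi)\,d\xi$. Propositions \ref{count} and \ref{ltwo} give
\[
\|u_r\|_\infty\ll2^{ar_k+(a-1/3)r'},\qquad\|u_r\|_2\ll2^{-\bar r/2}\tau|E|^{1/2}.
\]
(When $k=1$ we have $r'=0$.) Call $r$ \emph{low} if $2^{ar_k+(a-1/4)r'}\le c_1T$, and \emph{high} otherwise. Summing first over $r_k$, we find
\[
\sum_{r\text{ low}}\|u_r\|_\infty\ll c_1T\sum_{r_1,\dots,r_{k-1}}2^{-r'/12}.
\]
We fix $c_1$ so small that the left side is at most $T/2$. In the same way,
\[
\sum_{r\text{ high}}\|u_r\|_2\ll\tau|E|^{1/2}T^{-1/(2a)}\sum_{r_1,\dots,r_{k-1}}2^{-r'/(8a)}\ll\tau|E|^{1/2}T^{-1/(2a)}.
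\]
On $\{u>T\}$ the high terms sum to more than $T/2$. The claim follows from Chebyshev's inequality.
\end{proof}

\section{An overlap estimate for caps}\label{overlapsec}

\begin{theorem}\label{overlap}
Let $t>0$ and $b\ge1$. Let $C_1,\dots,C_M$ be caps of a convex body $K\subset\R^d$ with $|C_i|\le bt$. Suppose that they contain pairwise disjoint measurable sets $C_i'$ with $|C_i'|\ge t/b$. Then, with constants depending only on $d$ and $b$,
\begin{align}
\Bigl\|\sum_ia_i\1_{C_i}\Bigr\|_2^2&\ll t\sum_ia_i^2\qquad\text{for all real }a_i,\label{overlap2}\\
\Bigl\|\sum_i\1_{C_i}\Bigr\|_{p,\infty}^p&\ll tM.\label{overlapp}
\end{align}
\end{theorem}

\begin{proof}
We may assume that $a_i\ge0$. The statement is affine invariant, so by John's theorem we may assume that $K$ contains the unit ball and lies in the concentric ball of radius $d$. Sort the caps into $2d$ classes according to the index and the sign of the largest coordinate, in absolute value, of the outer normal. It suffices to treat one class. So let $k=d-1$, write points as $(x,z)\in\R^k\times\R$, and suppose that $C_i$ has outer normal $(v_i,-1)$ with $\|v_i\|_\infty\le1$.

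Let $\phi_0(x)=\min\{z:(x,z)\in K\}$, which is $+\infty$ outside the projection of $K$, and let $\Delta_0$ be its gap. We use the height $s=z-\phi_0(x)\ge0$ as a coordinate in place of $z$; this preserves volume. Then
\[
C_i=\{(x,s)\in K:s+\Delta_0(x,v_i)\le h_i\}
\]
for some $h_i>0$, which we may take to be at most the oscillation of $\langle x,v_i\rangle-z$ on $K$. That oscillation is $O(1)$. Contracting $K$ towards a point where $\langle x,v_i\rangle-z$ is largest, we see that $C_i$ contains a ball of radius $\gg h_i$ in the original coordinates.

For $\delta\in2^{\mathbb Z}$, let $\mathcal I_\delta$ be the set of $i$ with $\delta/2<h_i\le\delta$. Fix $\delta$ for the moment and put $\tau=t/\delta$. Let $\Delta$ and $S(\cdot)$ refer to the function $\phi=\phi_0/\delta$. For $i\in\mathcal I_\delta$, put $\xi_i=v_i/\delta$ and $S_i=S(\xi_i)=\{\Delta_0(\cdot,v_i)\le\delta\}$. Then
\begin{equation}\label{box}
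C_i\subset S_i\times[0,\delta].
\end{equation}
The projection of $C_i$ is $\{\Delta_0(\cdot,v_i)\le h_i\}$, which has volume at least $2^{-k}|S_i|$. Also $C_i$ has a vertical chord of length $\gg\delta$. Hence $|C_i|\asymp\delta|S_i|$, that is, $|S_i|\asymp\tau$.

Let $E_i=\xi_i+\frac12(S_i-S_i)^\circ$, so that $|E_i|\asymp1/\tau$. Let $\tilde S(\zeta)=\{\Delta(\cdot,\zeta)\le2\}$, which is the section of $\phi/2$ of slope $\zeta/2$. By Lemma \ref{stable},
\[
S_i\subset\tilde S(\zeta)\quad\text{and}\quad|\tilde S(\zeta)|\asymp\tau\qquad\text{for }\zeta\in E_i .
\]
So the disjoint sets $C_i'$ with $\zeta\in E_i$ all lie in $\tilde S(\zeta)\times[0,\delta]$, a set of volume $O(t)$. Thus each $\zeta$ belongs to $O(1)$ of the sets $E_i$, $i\in\mathcal I_\delta$. We also have
\[
u_\delta(x):=\sum_{i\in\mathcal I_\delta}a_i\1_{S_i}(x)\ll\tau\int\1\{x\in\tilde S(\zeta)\}\sum_{i\in\mathcal I_\delta}a_i\1_{E_i}(\zeta)\,d\zeta .
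\]
Apply Propositions \ref{ltwo} and \ref{weak} to $\phi/2$, the latter with $E=\frac12\bigcup E_i$. We obtain
\begin{equation}\label{udelta}
\delta\|u_\delta\|_2^2\ll t\sum_{i\in\mathcal I_\delta}a_i^2,\qquad\text{and}\qquad
\delta\|u_\delta\|_{p,\infty}^p\ll t\,\#\mathcal I_\delta\quad\text{if all }a_i=1 .
\end{equation}

It remains to sum over $\delta$. By \eqref{box}, almost everywhere
\[
\sum_ia_i\1_{C_i}\le\sum_{j\ge0}U_j,\qquad U_j(x,s)=\sum_\delta\1\{2^{-j-1}\delta<s\le2^{-j}\delta\}\,u_\delta(x).
\]
The terms of $U_j$ have disjoint supports. So \eqref{udelta} gives $\|U_j\|_2^2\ll2^{-j}t\sum a_i^2$, and $\|U_j\|_{p,\infty}^p\ll2^{-j}tM$ if all $a_i=1$. The triangle inequality in $L^2$ and in $L^{p,\infty}$ finishes the proof.
\end{proof}

By duality, \eqref{overlap2} is equivalent to
\begin{equation}\label{overlapdual}
\sum_i\Bigl(\int_{C_i}f\Bigr)^2\ll t\|f\|_2^2 .
\end{equation}

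\section{A moment estimate}\label{momentsec}

Let $\nu_*$ be the largest integer with $2^{\nu_*}\le(2d)^{-2d}|K|$. For $0\le\nu\le\nu_*$, the caps of \emph{level} $\nu$ are those given by Lemma \ref{cover} with $t=2^\nu$. Level $\nu_*+1$ consists of the single cap $K$. We list the caps of all levels as $C_i$, and write $\nu(i)$ for the level of $C_i$. Theorem \ref{overlap} applies to each level $\nu$ with $t=2^\nu$.

If $\nu(i)\ge1$, let $\mathcal E_i$ be the event that $C_i$ has an empty convex subset of volume at least $2^{\nu(i)-1}$. If $\nu(i)=0$, let $\mathcal E_i$ be the sure event. By taking the lowest available level, we see that
\begin{equation}\label{emptycap}
\text{every empty cap lies in some $C_i$ for which $\mathcal E_i$ occurs.}
\end{equation}
In the John position of $C_i$, a convex subset of volume $\gg|C_i|$ contains a ball of radius $\gg1$, and hence a cube of a fixed fine grid. So for $\nu(i)\ge1$ the event $\mathcal E_i$ forces one of $O(1)$ fixed subsets of $C_i$, each of volume $\gg2^{\nu(i)}$, to be empty. Therefore
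\begin{equation}\label{PE}
P(\mathcal E_i)\ll\exp(-c2^{\nu(i)}).
\end{equation}
Put $\Theta_i=2\bigl(2+|C_i|+\#(\eta\cap C_i)\bigr)^d\,\1_{\mathcal E_i}$. By \eqref{PE} and the Cauchy--Schwarz inequality, there is $c_0>0$ such that
\[
\|\Theta_i\|_6\ll\omega_i:=\exp(-c_02^{\nu(i)}).
\]

\begin{definition}
For $x,y\in K$ we put
\begin{align*}
Y_x&=\sum_i\Theta_i\1_{C_i}(x),&m(x)&=\sum_i\omega_i\1_{C_i}(x),\\
Y_{xy}&=\sum_i\Theta_i\1_{C_i}(x)\1_{C_i}(y),&G(x,y)&=\sum_i\omega_i\1_{C_i}(x)\1_{C_i}(y).
\end{align*}
\end{definition}

Note that $Y_{xy}\le Y_x$ and $G(x,y)\le m(x)$, and that $Y_x$ and $Y_{xy}$ take values in $\{0\}\cup[1,\infty)$.

\begin{proposition}\label{moment}
For almost all $x,y\in K$, almost surely $|D_xX|\le Y_x$ and $|D^2_{x,y}X|\le Y_{xy}$. Moreover $\|Y_x\|_6\ll m(x)$ and $\|Y_{xy}\|_6\ll G(x,y)$.
\end{proposition}

\begin{proof}
The last statement is the triangle inequality. For a finite set $S$, let $\mathcal N(S,\eta)$ be the convex set of affine functions that vanish on $S$ and are negative on $\eta\setminus S$. Let $I(S,\eta)$ be $1$ if this set is nonempty, and $0$ otherwise. For points in general position,
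\[
f_j=\sum_{S\subset\eta,\ \#S=j+1}I(S,\eta),\qquad A=\int_KI(\{z\},\eta)\,dz .
\]
(A lower-dimensional hull is counted among its own faces.) Each $S$ contributes at most $2$ in absolute value to $D^2_{x,y}X$. We claim that if the contribution is nonzero, then some $a\in\mathcal N:=\mathcal N(S,\eta)$ satisfies $a(x)\ge0$ and $a(y)\ge0$.

Put $\mathcal N_x=\{a\in\mathcal N:a(x)<0\}$, and define $\mathcal N_y$ likewise. If $x,y\in S$, the contribution is $\1\{\mathcal N\ne\emptyset\}$, and the claim is clear. If $x\in S$ and $y\notin S$, the contribution is $\1\{\mathcal N_y\ne\emptyset\}-\1\{\mathcal N\ne\emptyset\}$, and the claim is again clear. The case $y\in S$, $x\notin S$ is symmetric. If $x,y\notin S$, the contribution is
\[
\1\{\mathcal N_x\cap\mathcal N_y\ne\emptyset\}-\1\{\mathcal N_x\ne\emptyset\}-\1\{\mathcal N_y\ne\emptyset\}+\1\{\mathcal N\ne\emptyset\}.
\]
Suppose that no $a$ as in the claim exists. Then the connected set $\mathcal N$ is the union of its relatively open subsets $\mathcal N_x$ and $\mathcal N_y$. These meet whenever both are nonempty, so the contribution is zero. This proves the claim.

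If $\#\eta>d$, then $\eta\setminus S\ne\emptyset$, so $a$ is not constant, and $K\cap\{a\ge0\}$ is an empty cap containing $S$, $x$ and $y$. By \eqref{emptycap}, there is then an $i$ such that $\mathcal E_i$ occurs and $S\cup\{x,y\}\subset C_i$. If $\#\eta\le d$, a hyperplane through $\eta$ cuts off an empty cap of volume at least $|K|/2$, and the same conclusion holds with $C_i=K$. The sets $S\subset C_i$ contribute at most $2|C_i|$ in total if $X=A$, and at most $2(2+\#(\eta\cap C_i))^d$ if $X=f_j$. Hence $|D^2_{x,y}X|\le Y_{xy}$.

For $D_xX$, the contribution of $S$ is $\1\{\mathcal N\ne\emptyset\}$ if $x\in S$, and $\1\{\mathcal N_x\ne\emptyset\}-\1\{\mathcal N\ne\emptyset\}$ otherwise. If it is nonzero, some $a\in\mathcal N$ has $a(x)\ge0$, and we conclude as before.
\end{proof}

\begin{proposition}\label{mG}
We have $\|m\|_2^2\ll W$ and $|\{m>T\}|\ll WT^{-p}$ for all $T>0$. The kernel $G$ defines an operator on $L^2(K)$ of norm $\ll1$.
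\end{proposition}

\begin{proof}
Let $M_\nu$ be the number of caps of level $\nu$. Each of them contains a cap of volume between $c$ and $1$, so $|C_i\cap K(1)|\gg1$. Taking $f=\1_{K(1)}$ in \eqref{overlapdual} gives $M_\nu\ll2^\nu W$. By Theorem \ref{overlap}, the function $m_\nu=\sum_{\nu(i)=\nu}\1_{C_i}$ therefore satisfies
\[
\|m_\nu\|_2^2\ll4^\nu W,\qquad\|m_\nu\|_{p,\infty}^p\ll4^\nu W .
\]
By \eqref{overlapdual}, the positive semidefinite kernel $\sum_{\nu(i)=\nu}\1_{C_i}(x)\1_{C_i}(y)$ has norm $\ll2^\nu$. We sum these three bounds over $\nu$ with the weights $\exp(-c_02^\nu)$.
\end{proof}

\section{A dependence estimate}\label{depsec}

Put $H_x=\int_0^1P_sD_xX\,ds$. By \eqref{mehler} and Proposition \ref{moment},
\begin{equation}\label{Hbound}
\|H_x\|_6\ll m(x),\qquad\|D_yH_x\|_6\ll G(x,y).
\end{equation}
Let $\chi(s,a)=\1\{0<s\le a\}-\1\{a<s\le0\}$, so that $\int g'(s)\chi(s,a)\,ds=g(a)-g(0)$. Define
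\[
\kappa(s)=\int_K\chi(s,D_xX)H_x\,dx,\qquad\bar\kappa(s)=\E\kappa(s).
\]
Write $\sigma^2=\Var X$ and $\hat X=(X-\E X)/\sigma$. For every $C^1$ function $g$ with bounded derivative, \eqref{mehler} gives
\begin{equation}\label{kernel}
\E[\hat Xg(\hat X)]=\sigma^{-2}\,\E\int_\R g'(\hat X+s/\sigma)\kappa(s)\,ds .
\end{equation}
In particular $\int\bar\kappa=\sigma^2$. Random kernels of this kind are a standard tool in Stein's method \cite{CS,CRX}. We bound the fluctuations of $\kappa$ by the Poincar\'e inequality, following the second-order Poincar\'e method of Last, Peccati and Schulte \cite{LPS}. Their Kolmogorov bound involves fourth moments of $D_xX$, which are too large here; see \cite{Tra} for other bounds under weak moment assumptions.

\begin{proposition}\label{dep}
Suppose that $\sigma\ge1$. For $1\le\beta\le2$,
\begin{equation}\label{dep1}
\int_{-\sigma}^\sigma(1+|s|)^\beta\Var\kappa(s)\,ds\ll J_\beta:=\int_Km(x)^2\min(1+m(x),\sigma)^\beta\,dx .
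\end{equation}
Moreover, for every real $t$,
\begin{equation}\label{dep2}
\E\Bigl|\int_\R e^{its}(\kappa(s)-\bar\kappa(s))\,ds\Bigr|^2\ll W .
\end{equation}
\end{proposition}

\begin{proof}
The product rule for $D_y$ gives
\begin{equation}\label{product}
D_y\kappa(s)=\int_K\Bigl[\bigl(D_y\chi(s,D_xX)\bigr)(H_x+D_yH_x)+\chi(s,D_xX)\,D_yH_x\Bigr]dx .
\end{equation}
As functions of $s$, $|D_y\chi(s,D_xX)|$ and $|\chi(s,D_xX)|$ are indicators of subintervals of $[-2Y_x,2Y_x]$. Their lengths are at most $Y_{xy}$ and $Y_x$, respectively. Put $\Lambda_x=1+\min(2Y_x,\sigma)$. The norms of the two indicators in $L^2([-\sigma,\sigma],(1+|s|)^\beta ds)$ are then at most $Y_{xy}^{1/2}\Lambda_x^{\beta/2}$ and $Y_x^{1/2}\Lambda_x^{\beta/2}$. We have $Y^{1/2}\le Y$ for both variables, since neither takes values in $(0,1)$. Also
\[
\|\Lambda_x^{\beta/2}\|_6\ll\min(1+m(x),\sigma)^{\beta/2}.
\]
Apply Minkowski's inequality in $x$, and then H\"older's inequality with three factors in $L^6$. By Proposition \ref{moment} and \eqref{Hbound},
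\[
\Bigl(\E\int_{-\sigma}^\sigma(1+|s|)^\beta(D_y\kappa(s))^2ds\Bigr)^{1/2}\ll\int_KG(x,y)\,m(x)\min(1+m(x),\sigma)^{\beta/2}\,dx .
\]
Square and integrate over $y$. Then \eqref{dep1} follows from \eqref{poincare} and the boundedness of $G$.

For \eqref{dep2}, let $U=\int e^{its}\kappa(s)\,ds$. By \eqref{product},
\[
|D_yU|\le\int_K\bigl(Y_{xy}|H_x+D_yH_x|+Y_x|D_yH_x|\bigr)dx .
\]
So $\|D_yU\|_2\ll\int G(x,y)m(x)\,dx$. Applying \eqref{poincare} to the real and imaginary parts of $U$ gives $\E|U-\E U|^2\ll\|m\|_2^2\ll W$.
\end{proof}

\section{Proof of Theorem \ref{var}}\label{varsec}

The lower bound is the following result of B\'ar\'any and Reitzner \cite{BR1}, rescaled to unit intensity. See also the statement in \cite[Section 3]{BR2}.

\begin{proposition}\label{lower}
For every convex body $K\subset\R^d$ of sufficiently large volume, $\Var A\gg W$ and $\Var f_j\gg W$ for $0\le j\le d-1$.
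\end{proposition}

For the upper bound, \eqref{poincare} and Propositions \ref{moment} and \ref{mG} give
\[
\Var X\le\int_K\E Y_x^2\,dx\ll\|m\|_2^2\ll W .\qed
\]

\section{Proof of Theorem \ref{clt}}\label{cltsec}

We now know that $\sigma^2\asymp W$, so $\sigma$ is large by \eqref{growth}. Put
\[
L_1=\sigma^{-2}\int_\R\E|\kappa(s)|\min(1,|s|/\sigma)\,ds,\qquad L_2=\sigma^{-2}\int_{-\sigma}^\sigma\E|\kappa(s)-\bar\kappa(s)|\,ds .
\]
The next lemma uses the smoothing and self-bounding argument of Bolthausen \cite{Bol}.

\begin{lemma}\label{stein}
We have $\Kol(X)\ll L_1+L_2$.
\end{lemma}

\begin{proof}
Let $z\in\R$ and $\gamma>0$. Let $h$ be equal to $1$ on $(-\infty,z]$, equal to $0$ on $[z+\gamma,\infty)$, and linear in between. Let $Z$ be standard normal, and let $g$ be the bounded solution of
\[
g'(u)-ug(u)=h(u)-\E h(Z).
\]
Then $|g|\le2$ and $|g'|\le2$ by \cite[Lemma 2.4]{CGS}. Differentiating the equation gives
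\[
|g''(u)|\le2+2|u|+\gamma^{-1}\1_{[z,z+\gamma]}(u)
\]
almost everywhere. An interval of length $\gamma$ contains $\hat X$ with probability at most $\gamma+2\Kol(X)$. Hence for $|s|\le\sigma$,
\begin{equation}\label{increment}
\E|g'(\hat X+s/\sigma)-g'(\hat X)|\ll\frac{|s|}\sigma\Bigl(1+\frac{\Kol(X)}\gamma\Bigr).
\end{equation}
By \eqref{kernel},
\[
\E h(\hat X)-\E h(Z)=\sigma^{-2}\,\E\int_\R\bigl[g'(\hat X)\bar\kappa(s)-g'(\hat X+s/\sigma)\kappa(s)\bigr]ds .
\]
The range $|s|>\sigma$ contributes at most $4L_1$. In the range $|s|\le\sigma$, replacing $\kappa$ by $\bar\kappa$ costs at most $2L_2$, and what remains is bounded by \eqref{increment}. Taking the supremum over $z$ and removing the smoothing, we get
\[
\Kol(X)\le\gamma+CL_1\bigl(1+\Kol(X)/\gamma\bigr)+2L_2 .
\]
Choose $\gamma=2CL_1$, which is positive because $\int\bar\kappa=\sigma^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
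By Proposition \ref{mG}, $\int_{\{m>T\}}m^2\ll WT^{2-p}$. Therefore
\[
J_\beta\ll\|m\|_2^2+\int_1^\sigma T^{\beta-1}\int_{\{m>T\}}m^2\,dx\,dT\ll W\Bigl(1+\int_1^\sigma T^{\beta+1-p}\,dT\Bigr).
\]
Recall that $p=4$ for $d\le3$, that $p=3$ for $d=4$, and that $p=2+2/(d-2)<3$ for $d\ge5$. In all cases we obtain
\[
J_1\ll\sigma^3\varepsilon_d(W),
\]
and for $d\le3$ we also obtain $J_{3/2}\ll W$.

By the definition of $\kappa$, Proposition \ref{moment} and \eqref{Hbound},
\[
L_1\le\sigma^{-2}\int_K\E\bigl[|H_x|\,Y_x\min(1,Y_x/\sigma)\bigr]dx\ll\sigma^{-3}J_1\ll\varepsilon_d(W).
\]
By \eqref{dep1} and the Cauchy--Schwarz inequality,
\[
L_2\ll\sigma^{-2}\Bigl(J_\beta\int_{-\sigma}^\sigma\frac{ds}{(1+|s|)^\beta}\Bigr)^{1/2}.
\]
For $d\le3$ take $\beta=3/2$, which gives $L_2\ll1/\sigma$. For $d\ge4$ take $\beta=1$, which gives
\[
L_2\ll\bigl(\varepsilon_d(W)\,\sigma^{-1}\log\sigma\bigr)^{1/2}\ll\varepsilon_d(W).
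\]
Lemma \ref{stein} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{sharpsec}

Only the lower bounds remain. By Chebyshev's inequality, an integer-valued variable with variance $\sigma^2\ge1$ has an atom of mass $\gg1/\sigma$. So $\Kol(f_j)\gg W^{-1/2}$, which proves (i).

For (ii), let $d\ge4$. Write points as $x=(x_0,x')\in\R\times\R^{d-1}$, and put
\[
[x,z]=x_0z_0-\langle x',z'\rangle,\qquad q(x)=[x,x],\qquad\mathcal L=\{x:|x'|\le x_0\}.
\]
By affine invariance we may take $K=\mathcal L\cap\{x_0\le R\}$, with $R$ large. Lorentz boosts preserve $\mathcal L$, the form $[\cdot,\cdot]$ and volume. Integration over horizontal slices shows that
\begin{equation}\label{shell}
|\{x\in\mathcal L:a/2<q(x)\le a,\ x_0\le\rho\}|\gg a\rho^{d-2}\qquad\text{if }\rho\ge2\sqrt a .
\end{equation}
In this section $X$ is $-A$ or $-N$. The change of sign affects neither $\Kol(X)$ nor any estimate above. It ensures that $D_xX\ge-1$, and hence $H_x\ge-1$.

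\begin{lemma}\label{conewet}
We have $W\ll R^{d-2}$.
\end{lemma}

\begin{proof}
Every cap containing $x$ contains half of the convex set $K\cap(2x-K)$, which is symmetric about $x$. This set contains the following, all centred at $x$:
\begin{itemize}
\item a horizontal $(d-2)$-dimensional ball of radius $\sqrt{q(x)}$, orthogonal to $x'$;
\item a horizontal segment of half-length $x_0-|x'|\ge q(x)/(2x_0)$, parallel to $x'$;
\item the segment with endpoints $(1\pm b)x$, where $b=1-x_0/R$.
\end{itemize}
So its volume is $\gg b\,q(x)^{d/2}$, and $K(1)\subset\{q(x)\le C(1-x_0/R)^{-2/d}\}$. The slice of $\mathcal L\cap\{q\le a\}$ at height $x_0$ has volume $\ll ax_0^{d-3}$. Hence
\[
W\ll\int_0^Rx_0^{d-3}(1-x_0/R)^{-2/d}\,dx_0\ll R^{d-2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{apex}
There is a constant $T_0$ with the following property. For each $T\in[T_0,\sigma]$ that is a power of $2^{d-2}$, there is a set $V_T\subset K$ with $|V_T|\gg WT^{-p}$ on which $\E D_xX\gg T$ and $m(x)\ll T$. These sets are pairwise disjoint.
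\end{lemma}

\begin{proof}
Write $T=h^{-(d-2)}$, so that $h$ is a negative power of $2$. Since $T\le\sigma\ll R^{(d-2)/2}$, the product $hR$ is large. The sets
\[
V_T'=\{x\in\mathcal L:h^2/2<q(x)\le h^2,\ x_0\le h^2R/20\}
\]
are pairwise disjoint. By \eqref{shell} and Lemma \ref{conewet}, $|V_T'|\gg R^{d-2}h^{2d-2}\gg WT^{-p}$. By Proposition \ref{mG}, we have $m\ll T$ on a subset $V_T\subset V_T'$ of at least half the volume.

Fix $x\in V_T$. Call $z\in K$ \emph{swallowed} if $z\in\conv(\Pi_K\cup\{x\})\setminus\Pi_K$. Then $-D_xA$ is the volume of the swallowed set. Also $-D_xN+1$ is at least the number of points $z\in\eta$ that are swallowed with respect to $\eta\setminus\{z\}$. Using the Mecke formula for $N$, we get in both cases
\begin{equation}\label{swallow}
\E D_xX\ge\int_KP(z\text{ is swallowed})\,dz-1 .
\end{equation}
Consider the points $z\in\mathcal L$ with
\begin{equation}\label{goodz}
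1<q(z)\le2,\qquad[x,z]\le1/2,\qquad z_0\le R/10 .
\end{equation}
Take the boost that maps $(\sqrt{q(x)},0)$ to $x$. If $\tilde z\in\mathcal L$ has $1<q(\tilde z)\le2$ and $\tilde z_0\le1/(2h)$, then its image $z$ satisfies
\[
[x,z]=\sqrt{q(x)}\,\tilde z_0\le\frac12,\qquad z_0\le\frac{2x_0\tilde z_0}{\sqrt{q(x)}}\le\frac R{10}.
\]
So by \eqref{shell}, the points satisfying \eqref{goodz} have volume $\gg T$.

It remains to show that each such $z$ is swallowed with probability $\gg1$. Apply a boost after which $z=(b,0)$, with $1<b\le\sqrt2$. In the new coordinates $|x'|\le x_0\le1/2$. Let $B$ be the ball of radius $1/4$ about $y=2z-x$. Its points $u$ satisfy $b+1/4\le u_0\le2b+1/4$ and $|u'|\le3/4$. Thus $u\in\mathcal L$ and $10z-u\in\mathcal L$. In the original coordinates this gives $u_0\le10z_0\le R$, so $B\subset K$. In the new coordinates, consider the event that $\eta$ misses $\mathcal L\cap\{u_0\le b\}$ and the event that $y\in\conv(\eta\cap B)$. They are independent, and each has probability $\gg1$. The first gives $z\notin\Pi_K$, and the second gives $z=(x+y)/2\in\conv(\Pi_K\cup\{x\})$. By \eqref{swallow}, $\E D_xX\gg T$ once $T_0$ is large.
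\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}\textup{(ii)}]
We use \eqref{kernel} with $g(u)=-e^{-u^2/2}$. For $Z$ standard normal, put
\[
\Psi(a)=\E g(Z+a)-\E g(Z)=2^{-1/2}(1-e^{-a^2/4})\asymp\min(1,a^2).
\]
The functions $ug(u)$ and $g'(u)$ have bounded variation, and the first is odd. Hence, uniformly in $a$,
\[
|\E[\hat Xg(\hat X)]|\ll\Kol(X),\qquad|\E g'(\hat X+a)-\Psi'(a)|\ll\Kol(X).
\]
The Fourier transform of $g'$ is integrable. So by \eqref{dep2}, replacing $\kappa$ by $\bar\kappa$ in \eqref{kernel} costs $O(\sigma^{-2}\sqrt W)=O(1/\sigma)$. Since $\int|\bar\kappa|\ll\|m\|_2^2\ll\sigma^2$, we conclude that
\[
\Bigl|\sigma^{-1}\int_K\E\bigl[H_x\Psi(D_xX/\sigma)\bigr]dx\Bigr|=\Bigl|\sigma^{-2}\int_\R\Psi'(s/\sigma)\bar\kappa(s)\,ds\Bigr|\ll\Kol(X)+\frac1\sigma .
\]
We also have $\int_K\E\Psi(D_xX/\sigma)\,dx\ll\sigma^{-2}\|m\|_2^2\ll1$. Therefore
\begin{equation}\label{positive}
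\sigma^{-1}\int_K\E\bigl[(H_x+1)\Psi(D_xX/\sigma)\bigr]dx\ll\Kol(X)+\frac1\sigma ,
\end{equation}
and the integrand is nonnegative.

For almost every $x\in V_T$ we have $\E D_xX\ge2cT$ and $\|D_xX\|_2\ll T$. By the Cauchy--Schwarz inequality, the event $\mathcal A=\{D_xX\ge cT\}$ has probability $\gg1$. Since $D_xX+1\ge cT\1_{\mathcal A}$, inequality \eqref{psd} gives
\[
\E[(H_x+1)\1_{\mathcal A}]\ge cT\int_0^1\E[\1_{\mathcal A}P_s\1_{\mathcal A}]\,ds\ge cT\,P(\mathcal A)^2\gg T .
\]
On $\mathcal A$ we have $\Psi(D_xX/\sigma)\gg T^2/\sigma^2$. Summing over the values of $T$ in Lemma \ref{apex}, we obtain from \eqref{positive} that
\[
\Kol(X)+\frac1\sigma\gg\sigma^{-3}\sum_TT^3|V_T|\gg\frac1\sigma\sum_TT^{3-p}\asymp\varepsilon_d(W).
\]
For $d\ge4$ we have $\sigma\varepsilon_d(W)\to\infty$, so the term $1/\sigma$ on the left can be dropped.
\end{proof}

\appendix
\section{Proof of Corollary \ref{uniform}}

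We compare the two models inside a wet part, an idea familiar from \cite{Rei,Vu,Par2}. Let $|K|=n$. Let $X$ be the functional of $\Pi_K$, with mean $\mu$ and variance $\sigma^2$, and let $X_n$ be the same functional of $P_{K,n}$. Put
\[
t=C_1\log n,\qquad U=K(t),\qquad\alpha=|U|/n,\qquad\epsilon=\alpha\log n,
\]
where $C_1$ is a large constant. Then $\alpha n\ge\log n$, and \eqref{wet} gives $\epsilon\ll n^{-2/(d+1)}\log^2n$. On the other hand, \eqref{growth} gives $\varepsilon_d(W)\gg n^{-3/(2(d+1))}$. Thus
\begin{equation}\label{small}
\epsilon=o(\varepsilon_d(W))\qquad\text{uniformly in }K.
\end{equation}

Estimate \eqref{PE} holds in both models, and each level has $O(n)$ caps. An empty cap of volume at least $t$ contains an empty cap of volume $2^\nu$, where $t/2<2^\nu\le t$. So for $C_1$ large, such a cap exists with probability at most $n^{-10d}$ in either model. If there is none, then all vertices lie in $U$, and the polytope is the convex hull of the sample points in $U$.

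Let $j$ be the number of sample points in $U$. Given $j$, these points have the same law in the two models. By Bernstein's inequality, in both models
\begin{equation}\label{typical}
|j-\alpha n|\le C_2\sqrt{\alpha n\log n}
\end{equation}
outside an event of probability $n^{-10d}$. Write $\pi_\lambda$ for the Poisson probability function with mean $\lambda$. The ratio of the binomial to the Poisson probability of the value $j$ is $\pi_{(1-\alpha)n}(n-j)/\pi_n(n)$. In the range \eqref{typical}, Stirling's formula shows that this ratio is
\[
\exp\Bigl(O\Bigl(\alpha+\frac{1+(j-\alpha n)^2}n\Bigr)\Bigr)=1+O(\epsilon).
\]

In both models, the functional has $L^4$ norm $O(n^d)$, and so does the functional of the points in $U$. By the Cauchy--Schwarz inequality, the exceptional events therefore contribute $O(1/n)$ to second moments. It follows that for every measurable $F$ with $0\le F(u)\le1+(u-\mu)^2$,
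\[
\E F(X_n)=(1+O(\epsilon))\,\E F(X)+O(1/n).
\]
Apply this to indicators of half-lines, to the positive and negative parts of $u-\mu$, and to $(u-\mu)^2$. Since $\epsilon\ge1/n$ and $\sigma\ge1$, we get
\[
\sup_x|P(X_n\le x)-P(X\le x)|\ll\epsilon,\qquad|\E X_n-\mu|\ll\epsilon\sigma,\qquad\Var X_n=(1+O(\epsilon))\sigma^2 .
\]
Hence $\Var X_n\asymp W$ and $|\Kol(X_n)-\Kol(X)|\ll\epsilon$. By \eqref{small}, the upper and lower bounds for $\Kol(X)$ hold for $\Kol(X_n)$ as well. \qed

\end{document}
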